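# Hecke categories for the imprimitive complex reflection groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a Hecke category for both infinite families of spetsial complex reflection groups, $G(e,1,n)$ and $G(e,e,n)$, and more generally for every $G(de,e,n)$. It is a rigid monoidal triangulated category with invertible objects satisfying the braid relations. Its Grothendieck ring is exactly the Hecke algebra, over $\mathbb Z[q^{\pm1}]$ in the spetsial cases. Its morphism spaces categorify the canonical symmetrising trace. The construction uses Springer theory for the quantum general linear group at an $e$-th root of unity, framed through the quantum Frobenius.

## 1. Introduction

The Hecke category of a finite Coxeter group is the homotopy category of Soergel bimodules. Its Rouquier complexes satisfy the braid relations, its Grothendieck ring is the Hecke algebra, and its morphism spaces categorify the canonical trace. For Weyl groups, Lusztig's Fourier matrices come from the centres of its cells.

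The spetses programme [BMM] attaches unipotent degrees and Fourier matrices to certain complex reflection groups. The infinite families are $G(e,1,n)$ and $G(e,e,n)$ [Ma]. The category behind these data has been missing. In the words of Rogel and Thiel [RT], "a Hecke category for complex reflection groups still needs to be discovered". The best previous results I know are the following.

* Bonnafé and Rouquier [BoR] proposed the stable category of the Taft algebra as the category of the non-trivial cell of a cyclic group.
* Lacabanne [La] categorified the Fourier matrices of $G(e,1,n)$ using quantum general linear groups. Lacabanne, Tubbenhauer and Vaz [LTV] constructed an asymptotic category for one family of characters of $G(e,e,n)$.
* Gobet and Thiel [GT] defined Soergel-like bimodules for the cyclic group of order $e$. Their Grothendieck ring has rank $e(e-1)+1$ rather than $e$. Elias, Juteau and Young [EJY] studied Frobenius extensions for $G(e,e,3)$.
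* Oblomkov and Rozansky [OR] realised the Ariki–Koike algebra with *generic* parameters in the equivariant K-theory of framed matrix factorisations. Their parameters are equivariant weights, whereas the spetsial algebras require roots of unity.

### The result

Fix $n,e\ge1$. We treat two cases together.

**(I)** $R=\mathbb Z[q^{\pm1},u_2^{\pm1},\dots,u_d^{\pm1}]$ with $d\geq 1$ and $u_1=1$; $\;f(X)=\prod_{a=1}^d(1-u_aX^e)$; $\;r=de$.

**(II)** $R=\mathbb Z[q^{\pm1}]$; $\;f(X)=(1-q^{-1}X)(1+X+\dots+X^{e-1})$; $\;r=e$.

Let $H_f$ be the $R$-algebra generated by $X_1,\sigma_1,\dots,\sigma_{n-1}$, subject to the type $B_n$ braid relations, $(\sigma_i-q)(\sigma_i+1)=0$ and $f(X_1)=0$. Put $X_{i+1}=q^{-1}\sigma_iX_i\sigma_i$.

The elements $X^a\sigma_w$ with $0\le a_i<r$ and $w\in S_n$ form a basis [AK]. The coefficient of $1$ is a non-degenerate trace $\tau$ [MM].

In case (II), $H_f$ is the spetsial Hecke algebra of $G(e,1,n)$. In case (I), $H_f$ is $\mathbb Z/e$-graded by the degree in the $X_i$, and its neutral component is the Hecke algebra of $G(de,e,n)$ [A]. For $d=1$ this is the spetsial algebra of $G(e,e,n)$.

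Our categories carry grading shifts indexed by the monomials of $R$. The shift $\langle1\rangle$ has class $q^{-1}$. We write $\operatorname{Hom}^\bullet$ for the sum over all cohomological and grading shifts.

**Theorem A.** *In each case there is a $\mathbb C$-linear rigid monoidal triangulated category $\mathcal H_f$, with invertible objects $X_i$ and $\sigma_i$, having the following properties.*

1. *The objects $X_1,\sigma_1,\dots,\sigma_{n-1}$ satisfy the braid relations up to isomorphism, and $\sigma_iX_i\sigma_i\cong X_{i+1}\langle-1\rangle$. In case (I) with $d=1$ we have $X_1^e\cong\mathbf 1$.*
2. *The $r^nn!$ objects $X^a\sigma_w$ with $0\le a_i<r$ generate $\mathcal H_f$ under cones and shifts, and*
$$\operatorname{Hom}^\bullet(\mathbf 1,X^a\sigma_w)=\begin{cases}\mathbb C[x_1,\dots,x_n]&\text{if }a=0,\ w=1,\\0&\text{otherwise.}\end{cases}$$
*Here the $x_i$ have cohomological degree $0$ and internal degree $1$.*
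3. *$K_0(\mathcal H_f)\cong H_f$ as $R$-algebras. Every $\operatorname{Hom}^\bullet$ is finitely generated over $\mathbb C[x_1,\dots,x_n]$. The graded Euler characteristic of $\operatorname{Hom}^\bullet(\mathbf 1,\Phi)$ is $\tau([\Phi])/(1-q^{-1})^n$.*
4. *In case (I), $\mathcal H_f$ is $\mathbb Z/e$-graded. The Grothendieck ring of its neutral component is the Hecke algebra of $G(de,e,n)$.*

By part 1 and the presentations in [BMR], the braid group of $G(de,e,n)$ maps to the group of invertible objects of the neutral component. For $G(e,e,n)$ this needs the isomorphism $X_1^e\cong\mathbf 1$, and not only the equality of classes.

For $e=1$, case (I) is a coherent-sheaf counterpart of [OR]. To my knowledge the theorem is new for all non-real groups in the two spetsial families. Two comparisons connect it with the known categories.

**Theorem B.**

1. *For a cyclic group (case (II), $n=1$) there is an exact monoidal functor from $\mathcal H_f$ to the stable category of a Taft algebra. On $K_0$ it is the projection to $\mathbb Z[X]/(1+\dots+X^{e-1})$.*
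2. *For the real groups $S_n$, $B_n$, $D_n$ and $I_2(e)$, the category is generated by Bott–Samelson objects. The $\operatorname{Hom}^\bullet$ between any two of them lies in cohomological degree $0$ and is free over $\mathbb C[x_1,\dots,x_n]$, of the graded rank given by Soergel's Hom formula.*

I do not prove that Lacabanne's categories are the centres of cells of $\mathcal H_f$. Nor do I prove a monoidal equivalence with Soergel bimodules in the real cases. Exceptional groups are not treated.

**Method.** We quantise the coherent model of the affine Hecke category [B, BeR] using the reflection equation algebra (cf. [BBJ]). We add a framing, an idea taken from [OR], but place it in the *Frobenius twist* of the standard representation. This produces an object $K$ of class $f(X_1)$, and $\mathcal H_f$ is the quotient by $K$. The main step is to compute morphisms in this quotient (§6). It is a non-commutative analogue of Teleman's quantisation theorem [T].

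## 2. The quantum Springer categories

### 2.1 The quantum group

Let $\zeta$ be a primitive $e$-th root of unity. Let $V$ have basis $v_i$, where $1\le i\le n$ in case (I) and $0\le i\le n$ in case (II). Put $V_i=\langle v_j:j\le i\rangle$ and $\bar V=V/V_0$. Let $L_i=V_i/V_{i-1}$, of weight $\varepsilon_i$. In case (I) set $\varepsilon_0=0$. Write $\alpha_i=\varepsilon_{i+1}-\varepsilon_i$, and let $\lambda_i$ be the coefficient of $\varepsilon_i$ in a weight $\lambda$.

Define
$$\check R(v_i\otimes v_j)=\begin{cases}v_j\otimes v_i& i<j,\\ \zeta\, v_i\otimes v_i&i=j,\\ \zeta\, v_j\otimes v_i+(\zeta-1)v_i\otimes v_j&i>j.\end{cases}$$
The quantum matrix bialgebra coacts by $v_j\mapsto\sum v_i\otimes t_{ij}$. Its relations say that $\check R$ is a comodule map. Explicitly, for $i<j$ and $k<l$,
$$\begin{gathered}t_{jk}t_{ik}=t_{ik}t_{jk},\qquad t_{il}t_{ik}=\zeta t_{ik}t_{il},\qquad t_{il}t_{jk}=\zeta t_{jk}t_{il},\\ t_{jl}t_{ik}-t_{ik}t_{jl}=(\zeta-1)t_{jk}t_{il}.\end{gathered}\tag{1}$$
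The first two relations hold in every column and every row. Inverting the determinant gives, up to transposition, the Dipper–Donkin quantum group $G$.

A *staircase* is a set $Z$ of matrix positions closed under moving down and left. Suppose that $Z$ and $Z\sqcup\{(i,j)\}$ are staircases. By (1), modulo the variables in $Z$, the element $t_{ij}$ commutes with every generator up to a scalar. By induction from the PBW theorem, the quotient by the variables in $Z$ has a basis of ordered monomials, and $t_{ij}$ is a normal non-zero-divisor in it.

For $J\subset\{1,\dots,n-1\}$ let $P_J$ be the corresponding block upper triangular subgroup. Put $B=P_\emptyset$, and let $P$ be the largest $P_J$, the stabiliser of $V_0$. Modules over these groups are comodules over their coordinate algebras. We use the following standard facts [DD, Do].

**(Q1)** The $t_{ij}^e$ are central and generate a copy of the classical matrix bialgebra. This defines Frobenius twists, such as $V^{[1]}$.

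**(Q2)** Derived induction $R\mathrm{Ind}$ between parabolic subgroups is transitive, preserves bounded finite-dimensional complexes, and satisfies the tensor identity. For modules inflated from a Levi factor it may be computed in that factor.

**(Q3)** If $\lambda$ is weakly increasing on each block of $P_J$, then $R\mathrm{Ind}_B^{P_J}\lambda$ lies in degree $0$ and has Weyl's character. It has a unique $B$-stable line, whose weight is $\lambda$ reversed on each block.

For $J=\{i\}$, it vanishes if $\lambda_{i+1}-\lambda_i=-1$. If $\lambda_{i+1}-\lambda_i\le-2$, it lies in degree $1$, and its weights are those strictly between $\lambda$ and $s_i\lambda$, each once.

Let $c$ be the braiding of $G$-modules with $c_{V,V}=\check R$. Under $\check R$ the first argument can only move to a lower index, and the second changes only when the first does. Hence $c_{M,V}$ is defined for every $P_J$-module $M$. So is $c_{Y,M}$ when $Y$ is a diagonal block of $V$ for $P_J$. Examples are $Y=\bar V$ for $P$ and $Y=L_j$ for $B$.

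These maps are natural and multiplicative in $M$. They are module maps because $M$ is a subquotient of a $G$-module. When $M$ is a Frobenius twist they are the flip.

### 2.2 The algebra $S$

Define the framing algebra by
$$F=\operatorname{Sym}\Big(\bigoplus_a u_aV^{[1]}\Big)\ \text{ in case (I)},\qquad F=\operatorname{Sym}(V^{[1]}\otimes L_0^{-e})/(\varphi_0-1)\ \text{ in case (II)}.$$
Here $u_a$ denotes a grading shift, and $\varphi_j$ is the generator corresponding to $v_j$. In both cases $F$ is a polynomial ring with generators of weights $e(\varepsilon_j-\varepsilon_0)$, $j\geq1$.

Regard $\bar V$ and $V$ as objects of the Drinfeld centre of $\operatorname{Rep}P$, with half-braidings $c_{\bar V,M}$ and $c_{M,V}^{-1}$. They centralise each other. Let $E=V^*\otimes\bar V$, placed in internal degree $1$, and let $\beta$ be its self-braiding. Put
$$S=T(E)/(\operatorname{im}(1-\beta))\otimes F.$$
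This is a commutative algebra in the centre, where $F$ carries the flip. So graded $S$-modules in $\operatorname{Rep}P$ form a monoidal category. It acts by $\otimes_S$ on graded $S$-modules in $\operatorname{Rep}P_J$.

We make these modules explicit. An action of $E$ on $N$ is a map $x:\bar V\otimes N\to V\otimes N$. The relation in $S$ says that
$$x^{[2]}=(1\otimes x)(c_{\bar V,V}\otimes1)(1\otimes x)$$
intertwines the two copies of $\check R$. Put
$$\gamma=c_{N,V}^{-1}x,\qquad \gamma(v_j\otimes m)=\sum_i\gamma_{ij}m\otimes v_i,\qquad\gamma^{(2)}=(\gamma\otimes1)(1\otimes\gamma).$$
Naturality of $c_{-,V}$ gives $x^{[2]}=(\check R\otimes1)c_{N,V\otimes V}\gamma^{(2)}$. So the relation says that $\gamma^{(2)}$ intertwines $\check R$.

Thus an $S$-module is an equivariant $F$-module with an equivariant map $\gamma$ whose entries commute with $F$ and satisfy (1), where $\gamma_{i0}=0$. For a $P$-module $M$ and a $P_J$-module $M'$, multiplicativity of $c$ gives
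$$\gamma_{M\otimes N}=(1\otimes\gamma_N)(c_{\bar V,M}\otimes1),\qquad\gamma_{N\otimes M'}=(1\otimes c_{M',V}^{-1})(\gamma_N\otimes1).\tag{2}$$

### 2.3 Categories and functors

Let $Z$ be a staircase in columns $1,\dots,n$ that is a union of $P_J$-blocks. Consider the abelian category of graded $S$-modules in $\operatorname{Rep}P_J$ with $\gamma_{ij}=0$ for $(i,j)\in Z$. By (2), it is stable under the left action above and under right tensoring by characters of $P_J$. We write $X^\lambda=-\otimes\lambda$.

Let $A_Z$ be the quantum matrix algebra modulo the variables in $Z$ and in column $0$. The free module $\mathcal O(M)$ on a $P_J$-module $M$ has underlying space $A_Z\otimes F\otimes M$. Since $\mathcal O$ is exact,
$$\operatorname{Hom}^\bullet(\mathcal O(M),N)=\operatorname{Ext}^\bullet_{P_J}(M,N).\tag{3}$$
By adjunction, $X^\lambda\mathcal O(M)\cong\mathcal O(M\otimes\lambda)$, and likewise for left tensoring by $P$-modules.

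Let $\mathcal M(Z,J)$ be the thick subcategory of the derived category generated by the shifts of the $\mathcal O(M)$ with $M$ finite-dimensional. Let $Z_J$ be the set of positions below the diagonal blocks of $P_J$. Put
$$\mathcal M_J=\mathcal M(Z_J,J),\qquad\mathcal M=\mathcal M_\emptyset,\qquad\mathcal C=\mathcal M_{\{1,\dots,n-1\}}.$$
If $e=1$ and the framing is omitted, then in case (I) these are the categories of perfect complexes on $\mathfrak p_J/P_J$, $\mathfrak b/B$ and $\mathfrak g/G$, equivariant for scaling.

All derived categories are taken as stable $\infty$-categories. Then $\mathcal C$ is rigid monoidal and acts on every $\mathcal M(Z,J)$. **All functors below between these categories are $\mathcal C$-linear.** We use two formal facts.

* Adjoints of $\mathcal C$-linear functors are $\mathcal C$-linear, by rigidity.
* A functor taking free modules to complexes concentrated in degree $0$ is determined by the ordinary linear functor it induces on finite extensions of free modules. Such functors can therefore be compared in the abelian categories.

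There are two basic adjunctions.

The first is restriction of the group, $\mathrm{Res}$, with right adjoint $R\mathrm{Ind}$. We have
$$R\mathrm{Ind}\,\mathcal O(M)\cong\mathcal O(R\mathrm{Ind}\,M).\tag{4}$$
Indeed, $\mathcal O(M)$ is functorially filtered by modules $Y\otimes M\otimes Y'$, with $Y$ and $Y'$ modules for the larger group, so the tensor identity applies.

The second is the inclusion $\iota_*$ for $Z\subset Z'$, with left adjoint $\iota^*=A_{Z'}\otimes^L_{A_Z}-$. The functor $\iota_*$ preserves our subcategories. To see this, omit $F$. Then $\iota_*\mathcal O(M)$ is the quotient of a free module by a regular normal sequence, so it has finite-dimensional Tor. Filtering by the degree of generators builds it from finitely many free modules. Now tensor with $F$.

**Lemma 1.** *Let $J=\emptyset$ and $Z'=Z\sqcup\{(i,j)\}$. There are exact triangles*
$$X^{\varepsilon_j-\varepsilon_i}\langle1\rangle\xrightarrow{\ \xi_{ij}\ }\mathrm{id}\to\iota_*\iota^*,\qquad X^{\varepsilon_j-\varepsilon_i}\langle1\rangle[1]\to\iota^*\iota_*\to\mathrm{id}.$$

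*Proof.* More generally, suppose that $\gamma(\bar V_j\otimes N)\subset N\otimes V_i$ and $\gamma(\bar V_{j-1}\otimes N)\subset N\otimes V_{i'}$. Put $Y=V_i/V_{i'}$ and
$$\xi=\gamma\circ c_{L_j,N}^{-1}:N\otimes L_j\langle1\rangle\to N\otimes Y.\tag{5}$$
By (2) and naturality of $c_{L_j,-}$, the $S$-linearity of $\xi$ is the identity
$$(1\otimes c_{Y,V}^{-1})\gamma^{(2)}=\gamma^{(2)}(c_{L_j,\bar V}^{-1}\otimes1)$$
on $\bar V\otimes L_j\otimes N$. This is the relation $\check R^{-1}\gamma^{(2)}=\gamma^{(2)}\check R^{-1}$, passed to subquotients. Formula (2) also gives $\xi_{M\otimes N}=1\otimes\xi_N$, so $\xi$ is $\mathcal C$-linear.

Take $Y=L_i$. On weight vectors $\xi$ is a non-zero multiple of $\gamma_{ij}$. On a free module it is therefore injective, with cokernel $\iota_*\iota^*N$. This gives the first triangle. Since $\xi$ vanishes on $\iota_*N$, the first triangle computes the two cohomology modules of $\iota^*\iota_*N$. Truncation gives the second triangle. ∎

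## 3. The braid relations

Let $\pi_J^*=\iota^*\mathrm{Res}:\mathcal M_J\to\mathcal M$, with right adjoint $\pi_{J*}$. Put
$$\Theta_J=\pi_J^*\pi_{J*},\qquad T_i=\operatorname{fib}(\Theta_i\to\mathrm{id}),\qquad X_i=X^{\varepsilon_i-\varepsilon_0}.$$
Lemma 1 and (4) give
$$\pi_{i*}\mathcal O(\lambda)\cong\operatorname{cone}\big(\mathcal O(R\mathrm{Ind}(\lambda-\alpha_i))\langle1\rangle\to\mathcal O(R\mathrm{Ind}\,\lambda)\big).\tag{6}$$

**Proposition 2.**

(a) *$T_i$ commutes with $X^\lambda$ if $\lambda_i=\lambda_{i+1}$, and $T_i\Theta_i\cong\Theta_iT_i\cong\Theta_i\langle1\rangle$.*

(b) *$T_iX_{i+1}T_i\cong X_i\langle1\rangle$. In particular $T_i$ is invertible.*

(c) *The $T_i$ satisfy the type $A$ braid relations.*

*Proof of (a).* Such a $\lambda$ is a character of $P_i$, so $X^\lambda$ commutes with $\pi_i^*$ and with its adjoint. Since $R\mathrm{Ind}(-\alpha_i)=\mathbb C[-1]$, Lemma 1 gives a triangle
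$$\mathrm{id}\to\pi_{i*}\pi_i^*\to\mathrm{id}\langle1\rangle.$$
The unit splits both counit maps $\Theta_i\Theta_i\to\Theta_i$, so both have fibre $\Theta_i\langle1\rangle$.

*Proof of (b).* We use the factorisation of twists of [HLS]. In $\mathcal D=\mathcal M(Z_i,\emptyset)$ consider the functors $b=\mathrm{Res}$ and $a=X_{i+1}^{-1}\mathrm{Res}$ from $\mathcal M_i$. Let $b^R$ and $a^R$ be their right adjoints.

By (Q3), $a$ and $b$ are fully faithful and $b^Ra=0$. Their images generate $\mathcal D$, by the sequence $0\to L_i\to V_{i+1}/V_{i-1}\to L_{i+1}\to0$. So the functor
$$\Psi=\operatorname{cone}(bb^R\to\mathrm{id})\,\iota_*$$
takes values in the image of $a$.

The counit of $\Theta_i=\iota^*bb^R\iota_*$ factors through $\iota^*\iota_*$. The octahedral axiom and Lemma 1 give a triangle
$$\iota^*\Psi\to T_i[1]\to X^{-\alpha_i}\langle1\rangle[2].$$
The adjoint map $\Psi\to\iota_*T_i[1]$ is induced by the unit $bb^R\iota_*\to\iota_*\iota^*bb^R\iota_*$. Its cone is therefore a shift of $X^{-\alpha_i}bb^R\iota_*$. This cone is killed by $a^R$, because $R\mathrm{Ind}\,L_i=0$.

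Hence $\Psi\cong aa^R\iota_*T_i[1]$, and the first map of the triangle is the counit for $\iota^*a=X_{i+1}^{-1}\pi_i^*$. Its cone is $X_{i+1}^{-1}T_iX_{i+1}T_i[2]$. Comparing cones proves (b).

*Proof of (c).* The $\Theta_J$ are comonads, with maps $\Theta_J\to\Theta_{J'}$ for $J\supset J'$. So $\Theta_{\{i,j\}}$ maps compatibly to every word in $\Theta_i$ and $\Theta_j$.

Let $|i-j|>1$. Factor each side of the square formed by $\mathcal M_{\{i,j\}},\mathcal M_i,\mathcal M_j,\mathcal M$ as $\iota^*\mathrm{Res}$. This cuts it into four squares. In each, base change holds on free modules, by (Q2), (4) or Lemma 1. Thus $\Theta_{\{i,j\}}\cong\Theta_i\Theta_j$. So $T_iT_j$ is the total fibre of the square formed by $\Theta_{\{i,j\}},\Theta_i,\Theta_j,\mathrm{id}$, which is symmetric in $i$ and $j$.

Now take adjacent indices, and call them $1$ and $2$. Write $\pi=\pi_1$, and let $p^*:\mathcal M_{\{1,2\}}\to\mathcal M_1$ be the pull-back. We claim that the following square is cartesian:
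$$\begin{array}{ccc}p^*p_*&\longrightarrow&\pi_*\Theta_2\pi^*\\ \downarrow&&\downarrow\\ \mathrm{id}&\longrightarrow&\pi_*\pi^*.\end{array}\tag{7}$$

Grant the claim. Composing with $\pi^*$ and $\pi_*$ gives $\Theta_{\{1,2\}}\cong\Theta_1\times_{\Theta_1\Theta_1}\Theta_1\Theta_2\Theta_1$. Now $T_1T_2T_1$ is the total fibre of the cube of subwords of $\Theta_1\Theta_2\Theta_1$. In other words, it is the fibre of
$$\Theta_1\Theta_2\Theta_1\to\Theta_1\Theta_1\times_{\Theta_1\times_{\mathrm{id}}\Theta_1}(\Theta_1\Theta_2\times_{\Theta_2}\Theta_2\Theta_1).$$
Pulling back along $\Theta_1\to\Theta_1\Theta_1$ identifies it with the fibre of
$$\Theta_{\{1,2\}}\to\Theta_1\Theta_2\times_{\Theta_1\times_{\mathrm{id}}\Theta_2}\Theta_2\Theta_1.$$
This is symmetric in $1$ and $2$, which proves (c). We prove the claim in four steps.

*Step 1: reduction.* The variables of the $3\times3$ block generate a quantum matrix algebra. Inflation followed by extension of scalars maps the categories for $G=GL_3$ and $F=\mathbb C$ to ours. It takes $\mathcal O(M)$ to $\mathcal O(M)$ and commutes with $\mathrm{Res}$ and $\iota^*$. By (Q2), (4) and Lemma 1, it also commutes with their right adjoints. Its image generates $\mathcal M_1$ up to twists by characters of $P_{\{1,2\}}$.

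So we may assume $G=GL_3$ and $F=\mathbb C$. By the Koszul complex of $V\to L_3$, the objects $N=\mathcal O(L_3^k)$ with $k\ge3$ generate $\mathcal M_1$ over $\mathcal C$. We must show that the map
$$N'=\operatorname{fib}(p^*p_*N\to N)\longrightarrow N''=\pi_*T_2\pi^*N$$
is an isomorphism.

Call an object *linear* if it has a finite filtration with pieces $\mathcal O(M_j)\langle j\rangle[j]$, $j\geq0$. Its *terms* $M_j$ are its Tor groups with $\mathbb C$. The terms are functorial, and so are the differentials $\partial:M_j\to\mathcal O(M_{j-1})$ of the minimal free complex.

Consider a map of linear objects that is injective on $M_0$. If all $\partial$ of the source are injective, then by induction the map is injective on every term. If the terms also have equal dimensions, it is an isomorphism.

*Step 2: the source.* Over the full matrix algebra, $N$ is the quotient of a free module by the regular normal sequence $\gamma_{31},\gamma_{32}$. So it is linear. Its terms are the $P_1$-modules induced from $(0,0,k)$, $(0,1,k-1)$ and $(1,1,k-2)$; these are simple and are identified by their characters.

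By (Q3) and (4), $p_*N$ is linear. Its terms $M_0,M_1,M_2$ are the $G$-modules induced from the same weights. Their dimensions are
$$\tbinom{k+2}2,\qquad k^2-1,\qquad\tbinom{k-1}2.$$
Being $R\mathrm{Ind}$ of a module, $p_*N$ has no negative cohomology. So its differentials $\partial$ are injective.

They remain injective after applying $p^*$. Otherwise some $B$-eigenvector $v\in M_j$ would satisfy
$$0\ne\partial v\in\gamma_{31}M_{j-1}+\gamma_{32}M_{j-1}.$$
The $B$-stable line of $M_{j-1}$ has weight $(k,0,0)$ or $(k-1,1,0)$. So every $B$-eigenvector in the displayed space has third coordinate $-1$. This is impossible, since $M_j$ is a polynomial representation.

Thus $N'$ is linear with injective differentials. Its terms are $\ker(M_0\to L_3^k)$, $M_1$ and $M_2$.

*Step 3: the target.* By (6), $T_2\pi^*N$ is linear. Its zeroth term has weights $(0,m,k-m)$ for $1\le m\le k$. Its first term has these weights for $1\le m\le k-1$.

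Again by (6), $\pi_*\mathcal O(0,m,k-m)$ is linear, with terms of dimensions $m+1$ and $m-1$. Summing, $N''$ is linear with terms of dimensions $\binom{k+2}2-1$, $k^2-1$ and $\binom{k-1}2$. These agree with those of $N'$.

*Step 4: the zeroth term.* Here our map is a restriction of the natural map
$$M_0\to\mathrm{Ind}_B^{P_1}\mathrm{Ind}_B^{P_2}L_3^k.$$
The $P_2$-map $M_0\to\mathrm{Ind}_B^{P_2}L_3^k$ is non-zero in weight $(0,0,k)$, hence in weight $(0,k,0)$. So the displayed $P_1$-map is non-zero in weight $(0,k,0)$, hence in weight $(k,0,0)$. That weight space is the unique $B$-stable line, so the map is injective. This proves the claim. ∎

### The affine category

Say that an object is *built from* some others if it is obtained from them by finitely many cones and shifts, cohomological or internal.

Put $\sigma_i=T_i^{-1}$. Let $\mathcal A\subset\operatorname{Fun}_{\mathcal C}(\mathcal M,\mathcal M)$ be the full subcategory of objects built from words in the $X_i^{\pm1}$ and $\sigma_i^{\pm1}$. It is rigid monoidal, because it is generated by invertible objects. A *finite braid* is a word in the $\sigma_i^{\pm1}$.

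By Proposition 2(a) there are triangles
$$\sigma_i^{-1}\to\Theta_i\to\mathbf 1,\qquad\mathbf 1\langle1\rangle\to\Theta_i\to\sigma_i\langle1\rangle.\tag{8}$$
So there is a map $\sigma_i^{-1}\to\sigma_i\langle1\rangle$ whose cone is built from $\mathbf 1$. It follows that every finite braid is built from the $\sigma_w$.

By Proposition 2(b), this map is $T_i\to X_{i+1}T_iX_i^{-1}$. Put $\sigma_i^{(l)}=X_{i+1}^l\sigma_iX_i^{-l}$ for $l\in\mathbb Z$. We obtain maps
$$\sigma_i^{(l)}\to\sigma_i^{(l+1)}\quad\text{with cone built from }X^{(l+1)\alpha_i}.\tag{9}$$
Write $[\lambda,s_i\lambda]$ for the string of weights from $\lambda$ to $s_i\lambda$. We record two consequences.

**(B1)** By (9), $\sigma_iX^\lambda$ is built from $X^{s_i\lambda}\sigma_i$ and the $X^\mu$ with $\mu\in[\lambda,s_i\lambda]$. In particular every object of $\mathcal A$ is built from the $X^a\sigma_w$ with $a\in\mathbb Z^n$.

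**(B2)** By (6), (8) and (Q3), $\sigma_i^{\pm1}\mathcal O(\lambda)$ is built from the $\mathcal O(\mu)$ with $\mu\in[\lambda,s_i\lambda]$.

## 4. Morphisms in $\mathcal A$

Let $B_0$ be the diagonal torus. In case (II), let $B_1\subset B$ be the subgroup in which $t_{01}$ is also retained.

**Lemma 3.** *Let $B'$ be $B_0$ or $B_1$, and let $N$ be a $B$-module that is injective over $B'$. If $\operatorname{Ext}^\bullet_B(\mu,N)\ne0$, then $\mu$ is a weight of the $B'$-socle of $N$ plus a sum of roots $\varepsilon_j-\varepsilon_i$ $(i<j)$ for which $t_{ij}$ vanishes on $B'$.*

*Proof.* The subgroup $B'$ is a retract of $B$, so $\mathrm{Ind}_{B'}^B$ is exact. The weights of $I=\mathrm{Ind}_{B'}^B\mathbb C$ are sums of the stated roots. The standard resolution of $N$ has terms $N\otimes I^{\otimes j}$, $j\ge1$. It computes the Ext groups by a complex with terms $\operatorname{Hom}_{B'}(\mu,N\otimes I^{\otimes(j-1)})$. ∎

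Let $Q_+$ be the monoid generated by the $\varepsilon_j-\varepsilon_i$ with $0\le i<j\le n$. The functionals $\ell_j(\lambda)=\lambda_j+\dots+\lambda_n$, for $1\leq j\leq n$, are non-negative on $Q_+$. Lemma 3 and (3) give, in $\mathcal M$,
$$\operatorname{Hom}^\bullet(\mathcal O(\mu),\mathcal O(\nu))=0\quad\text{unless }\mu-\nu\in Q_+.\tag{10}$$
The same complex shows that $\operatorname{End}^\bullet(\mathcal O(0))$ is the weight zero part of $\mathcal O(0)$, namely $\mathbb C[\gamma_{11},\dots,\gamma_{nn}]$.

Write $h(\Phi)=\operatorname{Hom}^\bullet_{\mathcal A}(\mathbf 1,\Phi)$. This is invariant under conjugation by invertible objects.

**Proposition 4.** *The complex computing $h(\Phi)$ has a finite filtration whose pieces are shifts of $\operatorname{Hom}^\bullet(\mathcal O(\mu),\Phi\mathcal O(\nu))$. Here $\nu$ lies in a finite set independent of $\Phi$, and*
$$\nu_j\le0\ \text{ for all }j,\qquad\mu_1\ge0,\qquad\nu-\mu\in Q_+,\qquad\ell_1(\mu)=\ell_1(\nu).$$
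*Exactly one piece has $\mu=\nu$. It has $\mu=\nu=0$ and is given by evaluation on $\mathcal O(0)$.*

*Proof.* We first resolve the identity functor of $\mathcal M'=\mathcal M(\emptyset,\emptyset)$.

Let $\kappa$ be the antipode. For a staircase $Z\subset Z_\emptyset$, let $O_Z$ be the quotient of the coordinate algebra of $P$ by the $\kappa(t_{ij})$ with $(i,j)\in Z$. It is a $B$-bicomodule. Let $\mathbb D_Z$ be the derived functor of the cotensor product $N\mapsto N\,\square\,O_Z$.

The tensor identity $m\otimes y\otimes o\mapsto m_{(0)}\otimes y\otimes m_{(1)}o$ makes this functor linear over $\operatorname{Rep}P$. So it acts $\mathcal C$-linearly on $S$-modules. We have $\mathbb D_\emptyset=\mathrm{Res}\,R\mathrm{Ind}_B^P$ and $\mathbb D_{Z_\emptyset}=\mathrm{id}$.

Let $Z'=Z\sqcup\{(i,j)\}$. The element $\kappa(t_{ij})$ is a normal non-zero-divisor in $O_Z$. It is semi-invariant, of left weight $-\varepsilon_j$ and right weight $-\varepsilon_i$. Right multiplication by it commutes with the tensor identity and gives a triangle
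$$X^{-\varepsilon_i}\mathbb D_ZX^{\varepsilon_j}\to\mathbb D_Z\to\mathbb D_{Z'}.$$
So $\mathrm{id}_{\mathcal M'}$ is built from the functors $X^{\mu'}\mathrm{Res}\,R\mathrm{Ind}\,X^{-\nu}$, one for each subset of $Z_\emptyset$. Here $\mu'=-\sum\varepsilon_i$ and $\nu=-\sum\varepsilon_j$, summed over the positions $(i,j)$ in the subset. These positions satisfy $i>j\geq1$.

Now consider $\iota^*:\mathcal M'\to\mathcal M$. Put
$$C=\operatorname{cone}(\iota^*\iota_*\to\mathrm{id}),\qquad C'=\operatorname{cone}(\mathrm{id}\to\iota_*\iota^*).$$
Then $\iota_*C\cong C'\iota_*[1]$. The maps in the tower $\mathrm{id}\to C\to C^2\to\cdots$ become null after applying $\iota_*$. The image of $\iota^*$ generates $\mathcal M$, so the colimit of the tower is zero as a functor to $\operatorname{Ind}\mathcal M$.

Hence $h(\Phi)$ has a complete filtration whose $k$-th piece is a shift of
$$\operatorname{Hom}^\bullet(\iota^*C'^k\iota_*,\Phi)=\operatorname{Hom}^\bullet(C'^k,\iota_*\Phi\iota^*).$$
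By Lemma 1, $C'^k$ is built from functors $X^{-\delta}$, where $\delta$ is a sum of at least $k$ roots $\varepsilon_j-\varepsilon_i$ with $1\le i<j$.

Insert the resolution of $\mathrm{id}_{\mathcal M'}$. By adjunction and the equivalence $\operatorname{Fun}_{\mathcal C}(\mathcal C,\mathcal M')\simeq\mathcal M'$, the pieces become
$$\operatorname{Hom}^\bullet(\mathcal O(\mu'-\delta),\Phi\mathcal O(\nu)).$$
The stated conditions hold for $\mu=\mu'-\delta$. Each $\Phi\mathcal O(\nu)$ is a summand of an object built from finitely many $\mathcal O(\lambda)$. By (10), only finitely many pieces are non-zero. ∎

**Proposition 5.** *We have $h(\mathbf 1)=\mathbb C[x_1,\dots,x_n]$. If all $a_i\ge0$ and $(a,w)\ne(0,1)$, then $h(X^a\sigma_w)=0$.*

*Proof.* For $\Phi=\mathbf 1$, only the piece $\mu=\nu=0$ survives (10).

Suppose that $a\neq0$. By (B2), $X^a\sigma_w\mathcal O(\nu)$ is built from objects $\mathcal O(\lambda)$ with $\ell_1(\lambda)>\ell_1(\mu)$. So every piece vanishes.

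Suppose that $a=0$ and $w\ne1$. Let $j$ be the least index occurring in a reduced word for $w$. Then $\sigma_w$ is conjugate to $\sigma_jg$, where $g$ is a word in $\sigma_{j+1},\dots,\sigma_{n-1}$.

By (B2), $g$ preserves $\ell_{j+1}$. Also $\ell_{j+1}(\alpha_j)=1$ and $\ell_{j+1}(\mu-\nu)\le0$. Proposition 4 and (10) therefore give $h(X^{l\alpha_j}g)=0$ for $l\ge1$. Using (9) and conjugating by $X_j^l$, we get
$$h(\sigma_jg)\cong h(\sigma_j^{(l)}g)\cong h(X^{l\alpha_j}\sigma_jg)\qquad\text{for all }l\geq0.$$
The last space vanishes for large $l$, again by Proposition 4 and (10). ∎

## 5. The cyclotomic object

In case (I), the line $L_1^e\subset V^{[1]}$ gives maps $u_aX_1^e\to\mathbf 1$ through the action of $F$. Let $K$ be the product of their cones.

In case (II), the elements $t_{00}^{\pm1},t_{11}^{\pm1},t_{01}$ generate a Hopf subalgebra of the coordinate algebra of $P_J$ whenever $1\notin J$. For a comodule $M$ over this subalgebra, $c_{M,V}$ preserves every $V_j$ with $j\ge1$. By (2), right tensoring by a finite-dimensional such $M$ preserves $\mathcal M_J$.

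Put $y=t_{00}^{-1}t_{01}$. Let $\mathrm{St}$ be the span of $1,y,\dots,y^{e-1}$, and let $F_1=\mathbb C[\varphi_1]\cong\mathbb C[y^e]$. Then $F_1\otimes\mathrm{St}\cong\mathbb C[y]$ is the injective hull of the trivial comodule. So the inclusion $L_0\subset V_1$ admits an equivariant $F_1$-linear retraction
$$\rho:F_1\otimes V_1\otimes\mathrm{St}\to F_1\otimes L_0\otimes\mathrm{St}.$$
Use (5) with $j=1$ and $Y=V_1$, and define
$$K(N)=\operatorname{cone}\Big(N\otimes L_1\otimes\mathrm{St}\langle1\rangle\xrightarrow{\xi\otimes1}N\otimes V_1\otimes\mathrm{St}\xrightarrow{\rho}N\otimes L_0\otimes\mathrm{St}\Big)\otimes L_0^{-1}.$$

**Lemma 6.**

(a) *$K$ has class $f(X_1)$. It has a finite filtration whose first piece is $\mathbf 1$, whose last piece is a shift of $X_1^r$, and whose other pieces are shifts of $X_1^l$ with $0<l<r$.*

(b) *$K$ commutes with every $X^\lambda$, and with $\sigma_j$ for $j\ge2$.*

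(c) *$\operatorname{Hom}^\bullet(\mathcal O(\mu),K\mathcal O(\nu))=0$ if $\mu_1>\nu_1$.*

*Proof.* Part (a) follows from the definition.

(b) Move a character $L$ past the tensor factors using $c_{L,-}$. This commutes with the framing maps and with $\rho$, by naturality. By (2), it commutes with $\xi$ up to a non-zero scalar. So $K$ commutes with $X^\lambda$.

For $j\ge2$, the same formulas define $K$ on $\mathcal M_j$, compatibly with $\pi_j^*$. The base change map $K\pi_{j*}\to\pi_{j*}K$ is an isomorphism, because $K$ is built from powers of $X_1$ compatibly on both categories. So $K$ commutes with the counit $\Theta_j\to\mathrm{id}$, and hence with $T_j$.

(c) In case (I), $K\mathcal O(\nu)$ is $\mathcal O(\nu)$ modulo the framing variables of weight $e\varepsilon_1$. All remaining variables, and all roots in Lemma 3, have $\varepsilon_1$-coefficient at most $0$. Apply Lemma 3 with $B'=B_0$.

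In case (II), let $\bar N=\mathcal O(\nu)/\gamma_{11}$ be the cone of $\xi_{11}:\mathcal O(\nu)\langle1\rangle\to\mathcal O(\nu)$. The space in (c) is bounded below in internal degree. By the graded Nakayama lemma, it suffices to prove (c) for $K\bar N$.

On $\bar N$ the map $\xi$ lands in $\bar N\otimes L_0$, where $\rho$ is the identity. So
$$K\bar N=(\bar N/\gamma_{01})\otimes\mathrm{St}.$$
As a $B_1$-module this is filtered by twists of $F_1\otimes\mathrm{St}$, so it is injective. Its socle has the character of $\mathcal O(\nu)/(\gamma_{11},\gamma_{01},\varphi_1)$. All remaining variables, and all roots $\varepsilon_j-\varepsilon_i$ $(i<j)$ other than $\varepsilon_1-\varepsilon_0$, have $\varepsilon_1$-coefficient at most $0$. Apply Lemma 3 with $B'=B_1$. ∎

**Definition.** Let $\mathcal I\subset\mathcal A$ be the thick two-sided ideal generated by $K$. The *Hecke category* is the Verdier quotient
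$$\mathcal H_f=\mathcal A/\mathcal I.$$

## 6. Morphisms in the quotient

A thick ideal can kill more classes than its generator does. The next result rules this out.

**Theorem 7.** *If all $a_i\le r-1$, then $h(X^a\sigma_w)\to\operatorname{Hom}^\bullet_{\mathcal H_f}(\mathbf 1,X^a\sigma_w)$ is an isomorphism.*

We work in the ind-completion $\operatorname{Ind}\mathcal A$, where the product and $h$ commute with colimits. In this section "built from" also allows colimits.

Let $\mathcal P$ be the set of words in the $X_j^{\pm1}$ and $\sigma_j^{\pm1}$ with $j\ge2$. Its elements commute with $X_1$ and with $K$. For $m\in\mathbb Z$ put
$$\mathcal T_m=\{\Phi:\ h(X_1^{-l}g\Phi)=0\text{ for all }l>m\text{ and }g\in\mathcal P\},$$
$$\mathcal N_m=\{\Phi:\ Kb\Phi\in\mathcal T_m\text{ for every finite braid }b\}.$$
Both are closed under building. The first is stable under left multiplication by $\mathcal P$ and by $X_1^{-1}$. The second is stable under left multiplication by finite braids.

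**Lemma 8.** *If all $a_i\le m$ and $b'$ is a finite braid, then $X^ab'\in\mathcal N_m$.*

*Proof.* Apply Proposition 4 to $X_1^{-l}gKbX^ab'$. All $\nu_j\le0$, so by (B2) the object $bX^ab'\mathcal O(\nu)$ is built from objects $\mathcal O(\lambda)$ with $\lambda_j\le m$ for all $j\geq1$. On the other side, $g^{-1}X_1^l\mathcal O(\mu)$ is built from objects $\mathcal O(\mu')$ with $\mu_1'=\mu_1+l>m$. Every piece vanishes by Lemma 6(c). ∎

By Lemma 6(a), a shift of $KX_1^{-r}$ maps to $\mathbf 1$ with cone $D$ built from $X_1^{-1},\dots,X_1^{-r}$. Put
$$\Lambda=\operatorname{colim}(\mathbf 1\to D\to D^2\to\cdots),\qquad\Gamma=\operatorname{fib}(\mathbf 1\to\Lambda).$$
Then $\Lambda$ is built from the $X_1^{-l}$ with $l\ge0$, and $\Gamma$ is built from the $X_1^{-l}K$ with $l\ge r$.

Moreover $K\Lambda=0$. Indeed, let $\Phi$ be one of the invertible generators of $\mathcal A$. By (B1) and Lemma 8, $\Phi^{-1}$ lies in some $\mathcal N_m$. Since $D^k$ is built from the $X_1^{-l}$ with $l\geq k$, we get
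$$\operatorname{Hom}^\bullet(\Phi,KD^k)=h(KD^k\Phi^{-1})=0\qquad\text{for }k>m.$$

**Lemma 9.** *If $\Phi\in\mathcal N_m$, then $\Lambda\Phi\in\mathcal N_m$.*

*Proof.* It suffices to show that $K\sigma_w\Lambda\Phi\in\mathcal T_m$ for every $w\in S_n$. Either $\sigma_w\in\mathcal P$, or $\sigma_w=g'\sigma_1g$ with finite braids $g,g'\in\mathcal P$. In the first case $K\sigma_w\Lambda=0$. In the second it suffices to treat $K\sigma_1g\Lambda\Phi$.

Let $\sigma^\infty=\operatorname{colim}_l\sigma_1^{(l)}$, taken along the maps (9). This system is obtained by iterating the functor $X_2(-)X_1^{-1}$. Hence
$$\sigma^\infty X_1\cong X_2\sigma^\infty.$$
The cone of $\sigma_1\to\sigma^\infty$ is built from the $(X_2X_1^{-1})^j$ with $j\ge1$. Since $KX^\lambda g\Lambda=0$ for every $\lambda$, we get
$$K\sigma_1g\Lambda\Phi\cong K\sigma^\infty g\Lambda\Phi.$$
The right-hand side is built from the objects
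$$K\sigma^\infty gX_1^{-l}\Phi\cong X_2^{-l}K\sigma^\infty g\Phi.$$
Finally, $K\sigma^\infty g\Phi$ is built from $K\sigma_1g\Phi$ and the $(X_2X_1^{-1})^jKg\Phi$ with $j\geq1$. All of these lie in $\mathcal T_m$, which is stable under $X_2^{-1}$. ∎

*Proof of Theorem 7.* Put $W=X^a\sigma_w$. Choose a sequence $b_1,b_2,\dots$ in which each $\sigma_v$, $v\in S_n$, occurs infinitely often. Define
$$\Omega_0=\mathbf 1,\qquad\Omega_k=b_k^{-1}\Lambda b_k\,\Omega_{k-1},\qquad\Omega=\operatorname{colim}\Omega_k.$$
The fibre of $\mathbf 1\to\Omega$ is built from objects of $\mathcal I$.

For each $v$ we have $K\sigma_v\Omega_k=0$ for infinitely many $k$, so $K\sigma_v\Omega=0$. By (B1) and Lemma 6(b), $\Psi\Omega=0$ for all $\Psi\in\mathcal I$.

The ideal $\mathcal I$ is closed under duals, since $\Psi^\vee$ is a retract of $\Psi^\vee\Psi\Psi^\vee$. Hence $\operatorname{Hom}^\bullet(\Psi,\Omega W)=0$ for all $\Psi\in\mathcal I$. So $W\to\Omega W$ is the localisation of $W$ away from $\mathcal I$, and
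$$\operatorname{Hom}^\bullet_{\mathcal H_f}(\mathbf 1,W)=h(\Omega W).$$

It remains to show that $h$ kills the fibre of each map $\Omega_{k-1}W\to\Omega_kW$. This fibre is conjugate to $\Gamma\Phi$, where $\Phi=b_k\Omega_{k-1}Wb_k^{-1}$. By Lemmas 8 and 9, $\Phi\in\mathcal N_{r-1}$. Thus $h(X_1^{-l}K\Phi)=0$ for all $l\ge r$, and so $h(\Gamma\Phi)=0$. ∎

## 7. Proofs of the main theorems

**Proof of Theorem A.** The quotient $\mathcal H_f$ is rigid monoidal because $\mathcal A$ is.

*Part 1.* This follows from Proposition 2 and the fact that the $X_i$ commute. In case (I) with $d=1$, the object $K$ is the cone of a map $X_1^e\to\mathbf 1$.

*Part 2.* Consider the objects of $\mathcal H_f$ built from the $X^a\sigma_w$ with $0\le a_i<r$. By (8) and (B1), they are stable under left multiplication by $\sigma_i^{\pm1}$.

Since $K=0$ in $\mathcal H_f$, Lemma 6(a) shows that $X_1^r$ and $X_1^{-1}$ are built from $\mathbf 1,X_1,\dots,X_1^{r-1}$. So these objects are also stable under $X_1^{\pm1}$, and they exhaust $\mathcal H_f$. The Hom formula is Theorem 7 combined with Proposition 5.

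*Part 3.* Finite generation follows from part 2 and rigidity.

Proposition 2(a) gives $[T_i]([T_i]+1)=q^{-1}([T_i]+1)$. This is the quadratic relation for $\sigma_i=T_i^{-1}$. Together with the braid relations and $[K]=f(X_1)$, it yields a surjective algebra homomorphism
$$\psi:H_f\to K_0(\mathcal H_f).$$
Let $\chi$ be the graded Euler characteristic of $\operatorname{Hom}^\bullet(\mathbf 1,-)$. It is a well-defined $R$-linear map on $K_0(\mathcal H_f)$. By part 2,
$$\chi\circ\psi=\tau/(1-q^{-1})^n,$$
since the two sides agree on a basis. So $\ker\psi$ is a two-sided ideal on which $\tau$ vanishes. As $\tau$ is non-degenerate, $\ker\psi=0$.

*Part 4.* In case (I), every weight of $S$ has coordinate sum divisible by $e$. So $\mathcal M$ decomposes according to this sum modulo $e$. The $X_i$ shift the sum by one, while the $\sigma_i$ and $K$ preserve it. This grades $\mathcal A$ and $\mathcal H_f$, compatibly with $\psi$. ∎

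**Proof of Theorem B.**

*Part 1.* For $n=1$ we have $\mathcal M=\mathcal C$. So $\mathcal A$ is the subcategory of $\mathcal C$ built from the $\mathcal O(l(\varepsilon_1-\varepsilon_0))$, with the product reversed.

Restrict to the subgroup $t_{01}^e=0$, and take the derived fibre along the algebra map $S\to\mathbb C$ that kills $E$ and $\varphi_1$. This is a monoidal functor. It lands in complexes of comodules over the Hopf algebra generated by $y$ and $z^{\pm1}$, where $z=t_{00}^{-1}t_{11}$. Here
$$zy=\zeta yz,\qquad y^e=0,\qquad\Delta y=1\otimes y+y\otimes z.$$
Setting $z^e=1$ gives the Taft algebra. Its dual and its opposite are again Taft algebras.

The comodule $\mathrm{St}$ becomes projective, so $K$ vanishes in the stable category. Hence the functor factors through $\mathcal H_f$. It forgets the grading and sends $X_1$ to the generating character.

*Part 2.* The four groups arise as follows.

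* $S_n$ is case (I) with $d=e=1$.
* $B_n$ is case (II) with $e=2$. The extra generator is $X_1$.
* $D_n$ is the neutral component in case (I) with $d=1$ and $e=2$.
* $I_2(e)$ is the neutral component in case (I) with $d=1$ and $n=2$.

In the last two cases the extra generator is $X_1^{-1}\sigma_1X_1$.

For the extra generator take $\Theta_s=(-\otimes\mathrm{St})X_1^{-1}$ in type $B$, and $\Theta_s=X_1^{-1}\Theta_1X_1$ otherwise. In $\mathcal H_f$, every simple reflection $s$ then satisfies (8) and $\sigma_s\Theta_s\cong\Theta_s\langle-1\rangle$. The Bott–Samelson objects are the products of the $\Theta_s$. They generate, by (8).

We claim that $\operatorname{Hom}^\bullet(\mathbf 1,\sigma_w)=0$ for the positive lift $\sigma_w$ of every $w\ne1$ in the Coxeter group. For $w\in S_n$ this is part of Theorem A(2).

In types $B$ and $D$, decompose into double cosets for $S_n$. Up to a grading shift, any other $\sigma_w$ is $bX_1\cdots X_kb'$, with $k\geq1$ and finite braids $b,b'$. By (B1), it is built from objects $X^a\sigma_v$ with $0\ne a\in\{0,1\}^n$.

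In the dihedral case, up to a grading shift, $\sigma_w$ is conjugate to $\sigma_1$ or to $X_1^{e-j}X_2^j\sigma_1^\epsilon$, with $0<j<e$ and $\epsilon\in\{0,1\}$. In every case the claim follows from Theorem A(2).

By (8) and induction on the number of factors, a Bott–Samelson object $\Theta$ is filtered by grading shifts of objects $\sigma_v^{-1}$. Likewise, for a Bott–Samelson object $\Theta'$, each $\sigma_v\Theta'$ is filtered by grading shifts of objects $\sigma_w$. No cohomological shifts occur in either filtration.

So $\operatorname{Hom}^\bullet(\Theta,\Theta')$ is an iterated extension of grading shifts of $\mathbb C[x_1,\dots,x_n]$, all in cohomological degree $0$. By Theorem A(3), its graded rank is $\tau([\Theta^\vee][\Theta'])$. This is Soergel's formula. ∎
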